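\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rad}{rad}

\begin{document}

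\title{The number of modules over a plane curve singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motivic superpolynomial of a plane curve singularity over $\F_q$ is a polynomial in $q$ and depends only on the equisingularity type, as conjectured by Cherednik and Philipp. The result holds for any number of branches, in any rank, and in every characteristic, including mixed characteristic. The proof compares modules on a curve with modules on its blow-up by computing a homotopy cardinality. We give an application to wildly ramified orbital integrals for $GL_n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\cO,\fm)$ be a two-dimensional complete regular local ring with finite residue field $k=\F_q$, such as $k[[x,y]]$ or $\Z_p[[y]]$. By a \emph{curve} we mean $C=\Spec R$, where $R=\cO/(f)$ and $0\neq f\in\fm$ is squarefree. The normalization of $R$ is a product $S=\prod_b S_b$ of discrete valuation rings, one for each branch $b$. An $R$-submodule $M\subset S$ is called \emph{standard} if $SM=S$. There are finitely many of these, and Cherednik and Philipp \cite{CP1} record them in the \emph{motivic superpolynomial}
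\begin{equation}\label{eq:mot}
\mathcal{H}_C(t,a)=\sum_{M\text{ standard}} t^{\len(S/M)}\prod_{i=1}^{g(M)-1}(1+aq^i),
\end{equation}
where $g(M)=\dim_k M/\fm M$ is the number of generators. Its value at $t=1$, $a=0$ counts the points of the local compactified Jacobian, and is also an orbital integral.

For a single branch, Cherednik and Philipp conjectured that \eqref{eq:mot} is the DAHA superpolynomial of the knot of $C$. This is expected in turn to compute Khovanov--Rozansky homology; compare \cite{ORS,KTr}. Their conjecture contains a prediction about $C$ alone: \emph{the sum \eqref{eq:mot} is a polynomial in $q$, and depends only on the topological type of the singularity}. The prediction has since been extended to higher ranks and to several branches \cite{CP2,Che1,Che2}.

The known cases mostly come from explicit cell decompositions. These exist for $y^m=x^n$ with $m,n$ coprime \cite{Pio,GM}, and for some families with two Puiseux pairs \cite{Pio,CP1,GMO}. Higher ranks are computed for $y^2=x^n$ in \cite{HJ}, and related counts for thickened nodes in \cite{HJO}. For general curves, the strongest result we know is due to Kivinen and Tsai \cite{KTs}. Building on Waldspurger's work on Shalika germs \cite{Wal}, they prove the prediction at $t=1$, $a=0$, under a hypothesis of tame ramification. To our knowledge it has remained open for general $t$, even for one branch in large characteristic, and at $t=1$ in the wild case.

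The difficulty is that the modules are governed by the analytic type of $C$, which has moduli. If one sorts them by their leading valuations, the strata need not be affine spaces \cite{CP1}, and nothing obvious prevents their point counts from varying with the moduli. We show here that the totals do not vary.

We first say what replaces the topological type over a finite field. Blow up the closed point, then the points where the strict transform of $C$ meets the exceptional curve, and so on indefinitely. The centers form a rooted tree whose ends are the branches. Label each center by the degree of its residue field over $k$, and by the list of earlier exceptional curves whose strict transforms pass through it. The \emph{type} of $C$ is the isomorphism class of this labelled tree. It is determined by a finite part of the tree. When all degrees are $1$ it is the usual equisingularity type, which over $\mathbb{C}$ is equivalent to the embedded topological type \cite{Cas}.

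Given ranks $d_b\geq1$, put $S^{\bd}=\bigoplus_b S_b^{d_b}$, and call $M\subset S^{\bd}$ standard if $SM=S^{\bd}$.

\begin{theorem}\label{thm:main}
Fix a type, ranks $\bd$, and integers $\ell,g\geq0$. There is a polynomial $\Phi_{\ell,g}\in\Q[z]$ such that, for every $\cO$ with residue field $\F_q$ and every curve of this type on $\cO$,
\[
\#\{M\subset S^{\bd}\text{ standard}\mid \len(S^{\bd}/M)=\ell,\ g(M)=g\}=\Phi_{\ell,g}(q).
\]
Only finitely many $\Phi_{\ell,g}$ are nonzero. The count of all $R$-submodules with given $\ell$ and $g$ is likewise a polynomial in $q$ determined by the type and the ranks.
\end{theorem}

\begin{corollary}\label{cor:mot}
For each type there is a polynomial $H\in\Q[z,t,a]$ with $\mathcal{H}_C(t,a)=H(q,t,a)$ for all curves $C$ of that type.
\end{corollary}

\begin{proof}
Take all $d_b=1$ and $H=\sum_{\ell,g}\Phi_{\ell,g}(z)\,t^\ell\prod_{i=1}^{g-1}(1+az^i)$.
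\end{proof}

\begin{remark}
This proves the prediction stated above. We do not prove the further assertion of \cite{CP1} that $H$ is the DAHA superpolynomial.
\end{remark}

Our method comes from the count of augmentations of a Legendrian link by Ng, Rutherford, Shende and Sivek \cite{NRSS}. They start from the solutions of a filtered system of equations, whose number depends on choices. They let every invertible element of degree zero act on the solutions, whether or not it is closed, and account for the redundancy by homotopies. The result is a homotopy cardinality in the sense of \cite{BD}, and the correction factors telescope to an Euler characteristic.

We apply this to a fiber of the map which sends a module on $C$ to the module it generates on the blow-up of $C$. The solutions are now free resolutions with prescribed leading terms, and the count takes the form
\[
\#\{\text{modules}\}=\frac{\#\{\text{solutions}\}\cdot\#\{\text{homotopies}\}}{\#\{\text{changes of basis}\}}.
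\]
The main new observation is that, within a single fiber, the equations are unobstructed (Lemma~\ref{lem:vanish}). The right side is then $q$ raised to an Euler characteristic, and the moduli of $C$ do not enter.

Several other ingredients are borrowed. Counting lifts of leading terms is the technique of \cite{Pio,GKM}. Induction on blow-ups was used by Maulik \cite{Mau} for Euler characteristics of Hilbert schemes. The use of flags to keep track of Jordan types is as in Mellit's work \cite{Mel}. We also rely on Hubery's theorem on Hall polynomials \cite{Hub}.

One consequence is that the tameness hypothesis can be dropped from the polynomiality theorem of Kivinen and Tsai.

\begin{theorem}\label{thm:orb}
Let $F$ be any nonarchimedean local field, with ring of integers $\fo$ and residue field $\F_q$, and let $\gamma\in\mathfrak{gl}_n(\fo)$ be regular semisimple. The orbital integral at $\gamma$ of the characteristic function of $\mathfrak{gl}_n(\fo)$ is a polynomial in $q$. This polynomial depends only on the types and residue degrees of the local factors of $\fo[\gamma]$.
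\end{theorem}

Section~\ref{sec:parabolic} sets up a counting problem which is stable under blowing up. Theorem~\ref{thm:main} is proved in Section~\ref{sec:counting}. Section~\ref{sec:apps} treats orbital integrals, whose normalization is given there, and complex singularities.

\section{Parabolic lattices}\label{sec:parabolic}

Let $K_b$ be the fraction field of $S_b$, with normalized valuation $v_b$, and let $V=\bigoplus_bK_b^{d_b}$. For $u\in V$ we write $v_b(u)$ for the least valuation of a coordinate of $u$ in $K_b^{d_b}$. A \emph{lattice} is a finitely generated $R$-submodule of $V$ which spans $V$ over $\prod_bK_b$. Lengths are taken over $\cO$.

Let $x_1,x_2$ generate $\fm$. A \emph{boundary} consists of none, one, or both of the curves $D_i=\{x_i=0\}$, each with an integer \emph{order} $r_i\geq1$. No boundary curve may be a component of $C$. If $D_i$ is not in the boundary, we put $r_i=1$ and call $x_i$ auxiliary. A \emph{divisor} is a sum $D=\sum(a_i/r_i)D_i$ over the boundary curves, with $a_i\in\Z$. We put $v_b(D)=\sum(a_i/r_i)v_b(x_i)$.

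The type of a curve with boundary is defined as before, except that we also record which boundary curves pass through each center. It determines the residue degrees of the branches and the numbers $v_b(D)$. Indeed, far enough along a branch, only the latest exceptional curve passes through the center, and its valuation is $1$. One works back from there by pulling back divisors.

A \emph{parabolic lattice} is a family of lattices $M=(M_D)$, indexed by divisors, such that
\[
M_D\supset M_{D'}\quad\text{for }D\leq D',\qquad M_{D+D_i}=x_iM_D\quad\text{for boundary curves }D_i.
\]
For example, a collection $\theta=(\theta_b)$ of real numbers defines one by
\[
W^\theta_D=\{u\in V\mid v_b(u)\geq\theta_b+v_b(D)\text{ for all }b\}.
\]
The \emph{class} of $M\subset W^\theta$ is the function $c(D)=\len(W^\theta_D/M_D)$, which depends only on $D$ modulo integral divisors. Let $n(\theta,c)$ be the number of parabolic lattices in $W^\theta$ of class $c$.

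Put $\U=\Q[z^{\pm1},(z-1)^{-1},(z^2-1)^{-1},\dots]$. We call a count \emph{universal} if it is the value at $z=q$ of an element of $\U$ which depends only on the type of the curve with boundary and on the numerical parameters of the count (ranks, orders, $\theta$, $c$, and so on). We will show that $n(\theta,c)$ is universal.

It is useful to regard parabolic lattices as modules over
\[
\Lambda=\cO[\xi_1,\xi_2]/(\xi_1^{r_1}-x_1,\ \xi_2^{r_2}-x_2).
\]
This is a complete regular local ring with parameters $\xi_1,\xi_2$, and it is graded by the group $\Delta=\Z/r_1\times\Z/r_2$ of divisors modulo integral divisors. Identify $M_D$ with $M_{D+D_i}$ by multiplication by $x_i$, and form $\bigoplus_{D\in\Delta}M_D$. Let $\xi_i$ act by the inclusion $M_D\subset M_{D-D_i/r_i}$, or by $x_i$ if $x_i$ is auxiliary. Parabolic lattices contained in $M$ are then the same as graded $\Lambda$-submodules of finite colength.

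If $D_1$ is in the boundary, the \emph{restriction} of $M$ to $D_1$ is
\[
M|_{D_1}=M/\xi_1M=\bigoplus_{D\in\Delta}M_D/M_{D+D_1/r_1},
\]
graded as in the last expression. This is a graded module of finite length over the discrete valuation ring $\Lambda/\xi_1$, so it is a sum of uniserial modules. We call the list of their tops and lengths its \emph{shape}. The next lemma says that counts of parabolic lattices determine the distribution of shapes.

\begin{lemma}\label{lem:shape}
Fix a type of curve with boundary containing $D_1$, and suppose that $n(\theta,c)$ is universal for all orders and all $\theta,c$. Suppose also that $r_2=1$ or that $\cO/(x_1)$ contains a field. Then the number of $M\subset W^\theta$ of class $c$ for which $M|_{D_1}$ has a given shape is universal.
\end{lemma}

\begin{proof}
We first count pairs consisting of such an $M$, of any shape, and a chain of graded submodules
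\[
M|_{D_1}=U_0\supset U_1\supset\dots\supset U_L=0
\]
whose quotients have prescribed composition factors. Choose $\epsilon>0$ so that no interval $[\theta_b+v_b(D)-\epsilon,\ \theta_b+v_b(D))$ contains an integer. Choose $L'>L$ with $Lv_b(x_1)\leq\epsilon r_1L'$ for all $b$. Put $U_s=0$ for $s>L$, and let
\[
\widetilde M_{D+sD_1/(r_1L')}\subset M_D\qquad(0\leq s<L')
\]
be the preimage of $U_s$. Then $\widetilde M$ is a parabolic lattice for the orders $(r_1L',r_2)$.

By the choice of $\epsilon$ and $L'$, we have $W^{\theta-\epsilon}_{D+sD_1/(r_1L')}=W^\theta_D$ for $0\leq s\leq L$. Hence $\widetilde M\subset W^{\theta-\epsilon}$, and its class $\tilde c$ is determined by $c$ and the prescribed composition factors. Conversely, every parabolic lattice in $W^{\theta-\epsilon}$ of class $\tilde c$ comes from a unique pair. So the number of pairs is $n(\theta-\epsilon,\tilde c)$, which is universal.

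Next we require the quotients of the chain to be semisimple. The M\"obius function of an interval $U\subset U'$ of graded submodules vanishes unless $U'/U$ is semisimple. In that case it equals $\prod_j(-1)^{m_j}q^{m_j(m_j-1)/2}$, where the $m_j$ are the multiplicities of the simple modules. It is also the alternating sum, by length, of the numbers of strict chains from $U$ to $U'$. Thus the count with semisimple quotients is a fixed $\Z[q^{\pm1}]$-linear combination of the previous counts, and is universal.

Finally, the composition factors of $M|_{D_1}$ are determined by $\theta$ and $c$, so finitely many shapes are possible. For shapes $\sigma$ and $\tau$, let $e_{\sigma\tau}$ be the number of chains in a module $N$ of shape $\tau$ whose quotients are the radical layers of $\sigma$. This is a polynomial in $q$, by the existence of Hall polynomials for discrete valuation rings \cite[Chapter II]{Mac} and for cyclic quivers \cite{Rin,Hub}.

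Any such chain has $U_s\supset\rad^sN$. If equality holds for all $s$, then $\tau=\sigma$, since the radical layers determine the shape. So the matrix $(e_{\sigma\tau})$ is unitriangular when shapes are ordered by $\sum_s\len\rad^s$. We have shown that
\[
\sum_\tau e_{\sigma\tau}\cdot\#\{M\mid M|_{D_1}\text{ has shape }\tau\}
\]
is universal for each $\sigma$. Inverting the matrix finishes the proof.
\end{proof}

\section{Counting}\label{sec:counting}

The proof of Theorem~\ref{thm:main} is an induction on blow-ups. Every parabolic lattice $M$ generates a parabolic lattice $M'$ on the blow-up, and we will see that the number of $M$ which generate a given $M'$ depends only on the restriction of $M'$ to the exceptional curve. Lemma~\ref{lem:shape} supplies exactly this information about $M'$.

Let $\pi:X\to\Spec\cO$ be the blow-up of the closed point, with exceptional curve $E$. The strict transform of $C$ is a disjoint union of curves $C_P$, one for each point $P$ at which it meets $E$. As boundary on $X$ we take the strict transforms $D_i'$ of the boundary curves, with orders $r_i$, together with $E$, with order $r=\operatorname{lcm}(r_1,r_2)$. Every divisor on $X$ is uniquely of the form $\pi^*D+\frac nrE$ with $n\in\Z$.

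A parabolic lattice $M'$ on $X$ means a collection of parabolic lattices $M'_P$ for the curves $C_P$, each with the boundary components that pass through $P$. Taking direct sums over $P$, we view $M'$ as a family of lattices in $V$ indexed by divisors on $X$. Then $\pi_*M'=(M'_{\pi^*D})_D$ is a parabolic lattice for $C$. The formula for $W^\theta$ makes sense on $X$, and $\pi_*W^\theta=W^\theta$.

Given $M$, the intersection of all $M'$ with $M\subset\pi_*M'$ is again such an $M'$. We say that $M$ \emph{generates} it. By minimality, $M$ lies in $W^\theta$ if and only if the lattice it generates does.

Now fix $M'$, put $Y=\pi_*M'$, and define
\[
Y^n=\big(M'_{\pi^*D+\frac nrE}\big)_D,\qquad N=\bigoplus_{n\in\Z}Y^n/Y^{n+1}.
\]
We have $Y^0=Y$, $\xi_iY^n\subset Y^{n+r/r_i}$ and $Y^{n+r}=\fm Y^n$. Filter $\Lambda$ by giving $\xi_i$ the \emph{weight} $r/r_i$. Its associated graded ring is $A=k[\xi_1,\xi_2]$, graded by $\Delta\times\Z$. Then $N$ is a graded $A$-module, $Y$ is a complete filtered $\Lambda$-module, and $\gr Y=N_{\geq0}$ is the part of $N$ of nonnegative weight. All maps below preserve the $\Delta$-grading, and $\Hom(-,-)_n$ denotes the maps of weight $n$.

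Let $\cC$ be the category of finitely generated graded $A$-modules modulo those of finite length. The degrees of $\xi_1$ and $\xi_2$ generate a subgroup of index $r$ in $\Delta\times\Z$. So $\cC$ is a product of $r$ copies of the category of coherent sheaves on the weighted projective line with weights $(r_1,r_2)$, and in particular it is hereditary \cite{GL}. We write $\cQ$ for the sheaf of a graded free module $Q$, and $(n)$ for the shift which lowers weights by $n$. Maps $\cQ\to\cQ'$ are the same as maps $Q\to Q'$ of weight zero. The local cohomology $H^2_{(\xi_1,\xi_2)}(A)$ lies in negative weights, so
\begin{equation}\label{eq:H1}
\Ext^1(\cQ,\cQ')=0\quad\text{if no generator of $Q$ has smaller weight than a generator of $Q'$.}
\end{equation}

The module $N$ is a direct sum over the points $P$. On the summand at $P$, the element $\xi_i$ acts bijectively unless $P$ lies on the strict transform of $\{x_i=0\}$, and this happens for at most one $i$. It follows that $N_{\geq0}$ is generated in weights less than $r$, and that $N$ has no local cohomology. Thus $N$ is the module of sections of all twists of a torsion sheaf $\cN\in\cC$. In particular, $\Hom(\cQ,\cN(n))=\Hom(Q,N)_n$ and $\Ext^1(\cQ,\cN(n))=0$.

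The stalk of $\cN$ at $P$ is the restriction $M'_P|_E$. Subsheaves of $\cN$ correspond to parabolic lattices $M''$ on $X$ with $M'_{D+E/r}\subset M''_D\subset M'_D$ for all $D$. By the \emph{shape} of $\cN$ we mean the list, over all $P$, of the degree of $P$, the boundary curves through $P$, and the shape of the stalk.

Call a graded submodule $G\subset\gr Y$ \emph{admissible} if its weight zero part generates the sheaf $\cN$. Such a $G$ has finite colength.

\begin{lemma}\label{lem:gen}
A parabolic lattice $M\subset Y$ generates $M'$ if and only if $\gr M$ is admissible.
\end{lemma}

\begin{proof}
If $(\gr M)_0$ lies in a proper subsheaf of $\cN$, then the corresponding $M''\subsetneq M'$ satisfies $M\subset\pi_*M''$. Otherwise the lattice $M''$ generated by $M$ maps onto $\cN$. Then $M'_D=M''_D+M'_{D+E/r}$ for all $D$. Iterating gives $M'_D=M''_D+\fm M'_D$, so $M''=M'$ by Nakayama's lemma.
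\end{proof}

An admissible $G$ has no nonzero submodule of finite length, because $N$ has none. It therefore has a minimal graded free resolution
\[
0\longrightarrow Q_1\xrightarrow{\ \psi\ }Q_0\xrightarrow{\ \phi\ }G\longrightarrow0,
\]
with all generators in nonnegative weights. The following lemma is where admissibility is used.

\begin{lemma}\label{lem:vanish}
For every $n>0$, the map
\[
\delta_n:\Hom(Q_0,\gr Y)_n\oplus\Hom(Q_1,Q_0)_n\to\Hom(Q_1,\gr Y)_n,\qquad(\alpha,\beta)\mapsto\alpha\psi+\phi\beta,
\]
is surjective.
\end{lemma}

\begin{proof}
Since the generators have nonnegative weights, we may replace $\gr Y$ by $N$. The resolution gives an exact sequence $0\to\cQ_1\to\cQ_0\to\cN\to0$, so the cokernel of $\alpha\mapsto\alpha\psi$ is $\Ext^1(\cN,\cN(n))$. Let $Q^0$ be the summand of $Q_0$ generated in weight zero. The composite
\[
\Hom(\cQ_1,\cQ^0(n))\to\Ext^1(\cN,\cQ^0(n))\to\Ext^1(\cN,\cN(n))
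\]
sends $\beta$ to the class of $\phi\beta$. The first arrow is onto because $\Ext^1(\cQ_0,\cQ^0(n))=0$ by \eqref{eq:H1}. The second is onto because $\cQ^0\to\cN$ is an epimorphism and $\cC$ is hereditary.
\end{proof}

\begin{proposition}\label{prop:lifts}
Let $G$ be admissible, and let $B=\gr Y/G$. The number of parabolic lattices $M\subset Y$ with $\gr M=G$ is $q^\kappa$, where
\[
\kappa=\sum_{n>0}\big(\dim\Hom(Q_0,B)_n-\dim\Hom(Q_1,B)_n\big).
\]
The integer $\kappa$ depends only on the Hilbert functions of $B$ and $N$.
\end{proposition}

\begin{proof}
Let $\widetilde Q_i$ be filtered free $\Lambda$-modules with $\gr\widetilde Q_i=Q_i$. Let $Z$ be the set of pairs of filtered maps
\[
\widetilde Q_1\xrightarrow{\ \tilde\psi\ }\widetilde Q_0\xrightarrow{\ \tilde\phi\ }Y
\]
with leading terms $\psi$ and $\phi$, and with $\tilde\phi\tilde\psi=0$. Define $Z_m$ in the same way, but take both the maps and the equation modulo maps which raise the filtration by more than $m$. Then $Z_0$ is a point and $Z=\varprojlim Z_m$.

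To lift an element of $Z_{n-1}$ to $Z_n$, we must solve an equation $\delta_n(\alpha,\beta)=\rho$, where $\rho$ is determined by a choice of representatives. By Lemma~\ref{lem:vanish} there are exactly $|\ker\delta_n|$ solutions. Hence $Z\to Z_m$ is onto, and
\begin{equation}\label{eq:Z}
|Z_m|=\prod_{n=1}^m\frac{|\Hom(Q_0,\gr Y)_n|\cdot|\Hom(Q_1,Q_0)_n|}{|\Hom(Q_1,\gr Y)_n|}.
\end{equation}

For a pair in $Z$, the complex $0\to\widetilde Q_1\to\widetilde Q_0\to Y$ has exact associated graded complex. By completeness it is exact, and its maps are strictly compatible with the filtrations. So $M=\tilde\phi(\widetilde Q_0)$ has $\gr M=G$. Every $M$ with $\gr M=G$ arises in this way. Indeed, lifting the generators of $G$ gives a strict surjection $\tilde\phi$ onto $M$. Then $\gr\ker\tilde\phi=\ker\phi$, so $\psi$ lifts to a map into $\ker\tilde\phi$.

Let $U$ be the group of pairs $(u_0,u_1)$, where $u_i$ is a filtered automorphism of $\widetilde Q_i$ with leading term $1$. These need not commute with $\tilde\psi$. The group acts on $Z$ by
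\[
(\tilde\phi,\tilde\psi)\mapsto(\tilde\phi u_0^{-1},\ u_0\tilde\psi u_1^{-1}).
\]
Its orbits are the fibers of the map to the set of lattices $M$. For if two pairs give the same $M$, strictness lets us write $\tilde\phi'=\tilde\phi u_0$ and then $u_0\tilde\psi'=\tilde\psi u_1$, with $(u_0,u_1)\in U$.

Take $m$ so large that $B$ vanishes in weights above $m$. Every $M$ with $\gr M=G$ then contains $Y^{m+1}$, so $M$ depends only on the image of the pair in $Z_m$. The lattices we want are thus the orbits on $Z_m$ of the corresponding finite quotient $U_m$ of $U$, and
\begin{equation}\label{eq:U}
|U_m|=\prod_{n=1}^m|\End(Q_0)_n|\cdot|\End(Q_1)_n|.
\end{equation}

It remains to find the stabilizers. An element $(1+w_0,1+w_1)$ fixes a pair in $Z_m$ when $\tilde\phi w_0\equiv0$ and $w_0\tilde\psi\equiv\tilde\psi w_1$. By strict exactness, this holds precisely when $w_0\equiv\tilde\psi h$ and $w_1\equiv h\tilde\psi$ for a homotopy $h:\widetilde Q_0\to\widetilde Q_1$ which raises the filtration. Moreover $h$ is unique to this order. So every stabilizer has cardinality
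\begin{equation}\label{eq:H}
\prod_{n=1}^m|\Hom(Q_0,Q_1)_n|.
\end{equation}

The number of orbits is the product of \eqref{eq:Z} and \eqref{eq:H}, divided by \eqref{eq:U}. This is the homotopy cardinality of the $2$-groupoid of solutions, changes of basis, and homotopies. For $i=0,1$ we have
\[
\dim\Hom(Q_i,\gr Y)_n-\dim\Hom(Q_i,Q_0)_n+\dim\Hom(Q_i,Q_1)_n=\dim\Hom(Q_i,B)_n,
\]
so the quotient is $q^\kappa$. Finally, $\kappa$ depends only on the Hilbert function of $B$ and on the formal difference of the free modules $Q_0$ and $Q_1$. That difference is determined by the Hilbert function of $G$.
\end{proof}

To count the admissible submodules themselves, we use the main theorem of Hubery \cite{Hub}; see also \cite{DR}. For an affine quiver, it says that a Hall number, summed over the decomposition classes of any two of its three modules, is a polynomial in $q$ depending only on the three classes. A preprojective module is alone in its class. The class of a regular module records its summands in the exceptional tubes, and the degree and partition at each other point of its support.

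The weighted projective line with weights $(r_1,r_2)$ has a tilting bundle whose endomorphism ring is the path algebra of an acyclic affine quiver of type $\widetilde A$ \cite{GL}. After a sufficiently positive twist, the tilting functor takes any given finite set of line bundles to preprojective modules. It takes torsion sheaves to regular modules, and it preserves $\Hom$ and $\Ext^1$ among all of these. Hubery's theorem therefore gives the following.

\begin{itemize}
\item[$(*)$] Let $\cQ$ and $\cK$ be sums of line bundles in $\cC$, and let $\mathcal{F}$ be either a torsion sheaf or a sum of line bundles. The number of subsheaves of $\cQ$ isomorphic to $\cK$, with quotient isomorphic to $\mathcal{F}$, is a polynomial in $q$. It depends only on $r_1,r_2$, the degrees in $\Delta\times\Z$ of the line bundles, and the shape of $\mathcal{F}$ if $\mathcal{F}$ is torsion.
\end{itemize}

The orders of the groups $\Hom$, $\Ext^1$ and $\Aut$ of such sheaves are given by units of $\U$ which depend on the same data. Write $\Ext^1(\mathcal{F},\cK)_{\cQ}$ for the set of extension classes with middle term $\cQ$. By Riedtmann's formula, its cardinality is the number in $(*)$ multiplied by
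\[
|\Hom(\mathcal{F},\cK)|\,|\Aut\mathcal{F}|\,|\Aut\cK|\,/\,|\Aut\cQ|.
\]

\begin{proposition}\label{prop:graded}
The number of admissible $G$ with a given Hilbert function is the value at $q$ of an element of $\U$ which depends only on $r_1,r_2$, that function, and the shape of $\cN$.
\end{proposition}

\begin{proof}
Let $Q=Q^0\oplus Q^+$ be a graded free module, with $Q^0$ generated in weight zero and $Q^+$ in positive weights. We count the maps $\phi=(\phi^0,\phi^+):Q\to N$ whose image is admissible and has the given Hilbert function.

The image is admissible exactly when $\phi^0:\cQ^0\to\cN$ is an epimorphism. In that case $\ker\phi$ is free. A graded free module is determined by its Hilbert function, so prescribing the Hilbert function of the image amounts to prescribing the sheaf $\cK$ of $\ker\phi$ up to isomorphism.

Fix $\phi^0$, with kernel sheaf $\cK^0$. The kernel of $\phi$ is an extension of $\cQ^+$ by $\cK^0$. Up to sign, its class is the image of $\phi^+$ under the connecting map
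\[
\Hom(\cQ^+,\cN)\to\Ext^1(\cQ^+,\cK^0).
\]
This map is onto by \eqref{eq:H1}. So the number of maps $\phi$ is
\begin{equation}\label{eq:maps}
\sum_{[\cK^0]}\#\{\cQ^0\twoheadrightarrow\cN\text{ with kernel}\cong\cK^0\}\cdot|\Hom(\cQ^+,\cN)|\cdot\frac{|\Ext^1(\cQ^+,\cK^0)_{\cK}|}{|\Ext^1(\cQ^+,\cK^0)|}.
\end{equation}
The sum runs over a finite list of sums of line bundles: their generators have nonnegative weights, and their class in the Grothendieck group is $[\cQ^0]-[\cN]$. By $(*)$, the number \eqref{eq:maps} has the required form.

We now sort the maps $\phi$ by their image $G$. Let $m_j$ and $t_j$ be the numbers of minimal generators of $Q$ and of $G$ in degree $j\in\Delta\times\Z$. The number of surjections $Q\to G$ is
\[
|\Hom(Q,G)_0|\cdot\prod_j\prod_{i=0}^{t_j-1}(1-q^{i-m_j}).
\]
The first factor is determined by the Hilbert function. The product vanishes unless $t\leq m$, and is given by a unit of $\U$ if $t=m$. Induction on $m$ shows that the number of $G$ with each value of $t$ has the required form.

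Only finitely many $t$ can occur. Indeed, if $G$ agrees with $N$ in weights above $n_0\geq 0$, then $G$ is generated in weights at most $n_0+r$. Summing over $t$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:universal}
For every curve with boundary, the numbers $n(\theta,c)$ are universal.
\end{proposition}

\begin{proof}
Call a curve with boundary \emph{terminal} if $C$ is regular and the boundary is a single curve transverse to $C$. All centers far enough from the root of the tree are terminal. We induct on the largest number of successive blow-ups needed to reach a terminal center. This number depends only on the type.

In the terminal case, $W^\theta$ is a graded free module over the discrete valuation ring $R[\xi_1]/(\xi_1^{r_1}-x_1)$, with generators in degrees determined by $\theta$. The number of graded submodules with quotient isomorphic to $B$ is the number of surjections $W^\theta\to B$ divided by $|\Aut B|$. As $B$ is a sum of uniserial modules, this is given by an element of $\U$ depending only on $\theta$, the rank, and the tops and lengths of the summands. Finitely many $B$ have class $c$, so $n(\theta,c)$ is universal.

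In general, we sort the lattices $M\subset W^\theta$ by the lattice $M'\subset W^\theta$ on $X$ that they generate, and then by the Hilbert function $h$ of $\gr Y/\gr M$. Lemma~\ref{lem:gen} and Proposition~\ref{prop:lifts} give
\begin{equation}\label{eq:blowup}
n(\theta,c)=\sum_{M'\subset W^\theta}\ \sum_h\ q^{\kappa}\cdot\#\{G\text{ admissible}\mid\gr Y/G\text{ has Hilbert function }h\},
\end{equation}
where $h$ is subject to
\[
\sum_nh(D,n)=c(D)-\len\big(W^\theta_D/M'_{\pi^*D}\big)\qquad\text{for all }D\in\Delta.
\]

The ranges of summation are bounded in terms of the type and the parameters. The class of $M'$ is bounded because $M'_{D'}\supset M'_{\pi^*D}$ whenever $\pi^*D\geq D'$. The function $h$ is supported in weights less than $r\sum h$, because $\gr Y$ is generated in weights less than $r$ and the $\xi_i$ have weight at most $r$.

By Propositions~\ref{prop:lifts} and~\ref{prop:graded}, the inner sum in \eqref{eq:blowup} is given by an element of $\U$ which depends on $M'$ only through the classes of the $M'_P$ and the shapes of the $M'_P|_E$. The number of $M'$ with given classes and shapes is a product over $P$. The type of $C$ with its boundary determines the points $P$, their degrees, and the types of the $C_P$ with their boundaries.

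The completed local rings of $E$ contain a field. So by the inductive hypothesis and Lemma~\ref{lem:shape}, the factor at $P$ is the value at $q^{\deg P}$ of an element of $\U$ determined by these data. Since $\U$ is stable under $z\mapsto z^{\deg P}$, the sum \eqref{eq:blowup} is universal.
\end{proof}

\begin{remark}
As an illustration, take $f=y^3-x^4$, rank one, and no boundary. The strict transform is regular, so the standard modules are those which generate $M'=S$. Here $\cN$ is $k[u]/(u^3)$, with $u=y/x$. An admissible $G$ is a sequence of subspaces with $G_{n+1}\supset G_n+uG_n$, such that $G_0$ generates $k[u]/(u^3)$.

There are $1$, $q+q^2$ and $q^2$ choices of $G_0$ of dimension $3$, $2$ and $1$. In the last case $G_1$ may have dimension $3$ or $2$, and the second option has $\kappa=1$. All other $G$ have $\kappa=0$. We recover the known value
\[
\mathcal{H}_C(t,0)=1+(q+q^2)t+q^2t^2+q^3t^3.
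\]
\end{remark}

The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take as boundary a regular curve $D_1=\{x_1=0\}$ which is not a component of $C$, with order $1$, and take $\theta=0$. Parabolic lattices in $W^\theta$ are then just submodules $M\subset S^{\bd}$ of finite colength. The number $g(M)$ is the number of uniserial summands of $M|_{D_1}=M/x_1M$. By Proposition~\ref{prop:universal} and Lemma~\ref{lem:shape}, the number of $M$ with given $\ell$ and $g$ is the value at $q$ of some $\Psi_{\ell,g}\in\U$, which depends only on the ranks and the type of $(C,D_1)$.

Let $m$ be prime to all the residue degrees in the tree of $C$. The unramified extension of $\cO$ with residue field $\F_{q^m}$ carries a curve with boundary of the same type. So $\Psi_{\ell,g}$ takes integer values at infinitely many integers $q^m$, and a rational function with this property is a polynomial.

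For large $m$ we may instead choose $D_1$ so that its strict transform misses that of $C$. The type of $(C,D_1)$ is then determined by the type of $C$. The polynomials for the two choices agree at infinitely many points, so they are equal. Hence $\Psi_{\ell,g}$ depends only on the ranks and the type of $C$.

To pass to standard modules, sort all $M$ by the $S$-lattice $SM$, which is isomorphic to $S^{\bd}$. Let $e_b$ be the residue degree of $S_b$ over $k$. The generating series for $S$-sublattices of $S^{\bd}$ is $\prod_b\prod_{i=0}^{d_b-1}(1-q^{ie_b}t^{e_b})^{-1}$. The standard modules are therefore counted by the polynomials $\Phi_{\ell,g}$ defined by
\[
\sum_\ell\Phi_{\ell,g}(z)t^\ell=\prod_b\prod_{i=0}^{d_b-1}(1-z^{ie_b}t^{e_b})\cdot\sum_\ell\Psi_{\ell,g}(z)t^\ell .
\]
Finally, a standard module contains $\mathfrak{c}S^{\bd}$, where $\mathfrak{c}$ is the conductor of $R$. This bounds $\ell$ and $g$ independently of $m$. Outside these bounds $\Phi_{\ell,g}$ has infinitely many zeros, and so it vanishes.
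\end{proof}

\section{Orbital integrals and complex singularities}\label{sec:apps}

Let $F$, $\fo$ and $\gamma$ be as in Theorem~\ref{thm:orb}. Let $S$ be the integral closure of $\fo[\gamma]$ in $F[\gamma]$, so that the centralizer $T=F[\gamma]^\times$ of $\gamma$ has maximal compact subgroup $S^\times$. We normalize Haar measures so that $GL_n(\fo)$ and $S^\times$ have volume $1$, and put
\[
O_\gamma=\int_{T\backslash GL_n(F)}\mathbf{1}_{\mathfrak{gl}_n(\fo)}(h^{-1}\gamma h)\,dh.
\]

\begin{proof}[Proof of Theorem~\ref{thm:orb}]
The integral counts $\fo[\gamma]$-lattices in $F[\gamma]$ modulo the free abelian group generated by uniformizers of the factors of $S$; see \cite{Yun}. Each orbit contains exactly one lattice $M$ with $SM=S$.

The ring $\fo[\gamma]$ is the quotient of $\fo[y]$ by the characteristic polynomial of $\gamma$. It is thus a product of local rings $R_j$, each defining a curve on the completion of $\fo[y]$ at a maximal ideal. These completions are regular of dimension two, with residue fields $\F_{q^{e_j}}$, say. Lattices decompose accordingly, and so
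\[
O_\gamma=\prod_jH_j(q^{e_j},1,0),
\]
where $H_j$ is the polynomial of Corollary~\ref{cor:mot} for the type of $R_j$.
\end{proof}

In particular, elements over $\Q_p$ and over $\F_p((\varpi))$ with the same types and residue degrees have the same orbital integral, however small $p$ is.

We conclude with the corresponding statement over $\mathbb{C}$. For a reduced complex plane curve germ, the submodules of $S^{\bd}$ of colength $\ell$ form a projective Quot scheme. Those with $g$ generators form a locally closed subscheme $\operatorname{Quot}_{\ell,g}$.

\begin{corollary}
The Hodge--Deligne polynomial of $\operatorname{Quot}_{\ell,g}$ is $\Psi_{\ell,g}(uv)$. In particular, it is a polynomial in $uv$ with integer coefficients, and it depends only on the ranks and the embedded topological type.
\end{corollary}

\begin{proof}
By finite determinacy we may take the equation of the curve to be a polynomial. Spread out this equation, an embedded resolution with its centers, and the module $S^{\bd}/\fm^{\ell+1}S^{\bd}$ over a finitely generated subring of $\mathbb{C}$. After a localization, every map from this subring to a finite field $\F_q$ yields a curve of the same type, and the module specializes to the corresponding module for that curve. The fiber of $\operatorname{Quot}_{\ell,g}$ then has $\Psi_{\ell,g}(q)$ points. The assertion follows from Katz's theorem on varieties with polynomial point count \cite{Katz}.
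\end{proof}

\begin{remark}
Our argument does not apply as it stands to the Hilbert schemes of points of $C$, whose counts are conjecturally obtained from those above by a change of variables \cite{Che1,KTr}. An ideal is a submodule of $R$ rather than of $S$, and the condition $M\subset R$ is not inherited by the module that $M$ generates on the blow-up.
\end{remark}

\begin{thebibliography}{NRSS17}

\bibitem[BD01]{BD} J.~C. Baez and J.~Dolan, \emph{From finite sets to Feynman diagrams}, in Mathematics unlimited---2001 and beyond, Springer, 2001, 29--50.

\bibitem[Cas00]{Cas} E.~Casas-Alvero, \emph{Singularities of plane curves}, London Math. Soc. Lecture Note Ser. 276, Cambridge Univ. Press, 2000.

\bibitem[Che18]{Che1} I.~Cherednik, \emph{Riemann hypothesis for DAHA superpolynomials and plane curve singularities}, Commun. Number Theory Phys. 12 (2018).

\bibitem[Che23]{Che2} I.~Cherednik, \emph{Zeta-polynomials, superpolynomials, DAHA and plane curve singularities}, preprint, 2023.

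\bibitem[CP18]{CP1} I.~Cherednik and I.~Philipp, \emph{DAHA and plane curve singularities}, Algebr. Geom. Topol. 18 (2018), 333--385.

\bibitem[CP19]{CP2} I.~Cherednik and I.~Philipp, \emph{Modules over plane curve singularities in any ranks and DAHA}, J. Algebra 520 (2019).

\bibitem[DR17]{DR} B.~Deng and S.~Ruan, \emph{Hall polynomials for tame type}, J. Algebra 475 (2017); arXiv:1512.03504.

\bibitem[GL87]{GL} W.~Geigle and H.~Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite dimensional algebras}, Lecture Notes in Math. 1273, Springer, 1987, 265--297.

\bibitem[GKM06]{GKM} M.~Goresky, R.~Kottwitz, and R.~MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006), 130--146.

\bibitem[GM13]{GM} E.~Gorsky and M.~Mazin, \emph{Compactified Jacobians and $q,t$-Catalan numbers, I}, J. Combin. Theory Ser. A 120 (2013), 49--63.

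\bibitem[GMO22]{GMO} E.~Gorsky, M.~Mazin, and A.~Oblomkov, \emph{Generic curves and non-coprime Catalans}, preprint, 2022.

\bibitem[HJ23]{HJ} Y.~Huang and R.~Jiang, \emph{Motivic Coh and Quot zeta functions of singular curves}, preprint, 2023.

\bibitem[HJO26]{HJO} Y.~Huang, R.~Jiang, and A.~Oblomkov, \emph{Sheaves on nodal singularities I}, arXiv:2610.34676.

\bibitem[Hub10]{Hub} A.~Hubery, \emph{Hall polynomials for affine quivers}, Represent. Theory 14 (2010), 355--378; arXiv:math/0703178.

\bibitem[Kat08]{Katz} N.~M. Katz, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008), 555--624.

\bibitem[KTr23]{KTr} O.~Kivinen and M.-T.~Q. Trinh, \emph{The Hilb-vs-Quot conjecture}, preprint, 2023.

\bibitem[KTs22]{KTs} O.~Kivinen and C.-C. Tsai, \emph{Shalika germs for tamely ramified elements in $GL_n$}, preprint, 2022.

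\bibitem[Mac95]{Mac} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.

\bibitem[Mau16]{Mau} D.~Maulik, \emph{Stable pairs and the HOMFLY polynomial}, Invent. Math. 204 (2016), 787--831.

\bibitem[Mel20]{Mel} A.~Mellit, \emph{Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers}, Ann. of Math. (2) 192 (2020), 165--228.

\bibitem[NRSS17]{NRSS} L.~Ng, D.~Rutherford, V.~Shende, and S.~Sivek, \emph{The cardinality of the augmentation category of a Legendrian link}, Math. Res. Lett. 24 (2017); arXiv:1511.06724.

\bibitem[ORS18]{ORS} A.~Oblomkov, J.~Rasmussen, and V.~Shende, \emph{The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link}, Geom. Topol. 22 (2018), 645--691.

\bibitem[Pio07]{Pio} J.~Piontkowski, \emph{Topology of the compactified Jacobians of singular curves}, Math. Z. 255 (2007), 195--226.

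\bibitem[Rin93]{Rin} C.~M. Ringel, \emph{The composition algebra of a cyclic quiver}, Proc. London Math. Soc. (3) 66 (1993), 507--537.

\bibitem[Wal89]{Wal} J.-L. Waldspurger, \emph{Sur les germes de Shalika pour les groupes lin\'eaires}, Math. Ann. 284 (1989), 199--221.

\bibitem[Yun13]{Yun} Z.~Yun, \emph{Orbital integrals and Dedekind zeta functions}, in The legacy of Srinivasa Ramanujan, Ramanujan Math. Soc. Lect. Notes Ser. 20, 2013.

\end{thebibliography}

\end{document}
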